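\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{\textbf{Uniform lower bound and long-time limit of the radius of spatial analyticity for the KdV equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the radius of spatial analyticity of a solution to the KdV equation on the line stays above a positive constant for all time. This improves the bound $t^{-1/4}$ of [Huang, Wang, New lower bounds on the radius of spatial analyticity for the KdV equation, J. Differential Equations, 2019]. We also show that the radius converges as $t\to\pm\infty$. Its limit is the smaller of two numbers: one is computed from the conservation laws, and the other is the radius of the tallest soliton. The proofs rest on an estimate for the polynomial conserved energies that is uniform in their order, and on a soliton resolution theorem that requires no weighted decay of the datum.
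\end{abstract}

\section{Introduction}

This paper deals with real-valued solutions of the Korteweg-de Vries (KdV) equation
\begin{align}\label{kdv}
u_t+u_{xxx}+uu_x=0,\quad t,x\in\R,\qquad u(0,x)=u_0(x).
\end{align}
The Sobolev theory of \eqref{kdv} is well developed. Global well-posedness was proved by Bona and Smith \cite{BS} for smooth data, by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in $H^s(\R)$ for $s>-\frac34$, and by Killip and Vi\c{s}an \cite{KV} in $H^{-1}(\R)$.

Our data belong to the Gevrey space $G^\sigma$, $\sigma>0$, with norm
$$
\|f\|_{G^\sigma}=\|e^{\sigma|\xi|}\widehat f(\xi)\|_{L^2},\qquad \widehat f(\xi)=(2\pi)^{-\frac12}\int_\R e^{-ix\xi}f(x)\dd x .
$$
A bounded set in $G^\sigma$ extends to a locally bounded family of holomorphic functions on the strip $S_\sigma=\{z:|\im z|<\sigma\}$. The radius of spatial analyticity of the solution is
$$
\sigma(t)=\sup\{\sigma>0: u(t)\in G^\sigma\}.
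$$
Gruji\'c and Kalisch \cite{GK} showed that a solution starting in $G^{\sigma_0}$ remains there for a short time. For long times there are two questions. How small can $\sigma(t)$ become? Does $u(t)$ stay in $G^{\sigma_0}$ forever? The second one is recorded as open in \cite{HW}.

The first question has received a sequence of partial answers. Kato and Masuda \cite{KM} proved that $\sigma(t)$ is bounded below on each bounded time interval. For large $|t|$, Bona and Gruji\'c \cite{BG} obtained $\sigma(t)\gtrsim e^{-ct^2}$, and Bona, Gruji\'c and Kalisch \cite{BGK} obtained $\sigma(t)\gtrsim|t|^{-12}$. Selberg and da Silva \cite{SdS} introduced an almost conservation law in $G^\sigma$ and reached $|t|^{-\frac43-\epsilon}$, and Tesfahun \cite{Te} removed the $\epsilon$. Huang and Wang \cite{HW} added two correction terms to the energy, in the manner of the $I$-method, and proved $\sigma(t)\gtrsim|t|^{-\frac14}$. To our knowledge this is still the best bound on the line; see the recent accounts in \cite{AK,BC}. On the circle, Kappeler and P\"oschel \cite{KP} obtained a time-independent bound by means of Birkhoff coordinates. Our first result shows that the radius does not decay on the line either.

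\begin{theorem}\label{thm1}
Let $\sigma_0>0$, $u_0\in G^{\sigma_0}$, and $\sigma_1=\min\big\{\sigma_0,\,(100\|u_0\|_{G^{\sigma_0}})^{-\frac23}\big\}$. Then the solution of \eqref{kdv} satisfies
$$
\|u(t)\|_{G^{\sigma_1}}\le 3\|u_0\|_{G^{\sigma_1}},\qquad t\in\R .
$$
In particular, $\sigma(t)\ge\sigma_1$ for all $t$. If $\sigma_0^{3/2}\|u_0\|_{G^{\sigma_0}}\le\frac1{100}$, then $u(t)$ stays bounded in $G^{\sigma_0}$.
\end{theorem}

We next determine the exact long-time behavior of $\sigma(t)$. Put $q=-u/6$ and $q_0=-u_0/6$. Let
$$
E_0(q)=\int q^2\dd x,\qquad E_1(q)=\int (q_x^2+2q^3)\dd x,\qquad E_n(q)=\int \big((\partial_x^nq)^2+\cdots\big)\dd x
$$
be the classical conserved energies, defined in \eqref{En} below. Set
\begin{align}\label{sigmastar}
\EE_\sigma(q)=\sum_{n=0}^\infty\frac{(2\sigma)^{2n}}{(2n)!}|E_n(q)|,\qquad \sigma_*=\sup\{\sigma:\EE_\sigma(q_0)<\infty\}.
\end{align}
Let $-\kappa_1^2<-\kappa_2^2<\cdots$, with $\kappa_j>0$, be the negative eigenvalues of $-\partial_x^2+q_0$. There may be infinitely many. If there are fewer than $j$, we read $\pi/(2\kappa_j)$ as $+\infty$.

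\begin{theorem}\label{thm2}
Let $\sigma_0>0$ and $u_0\in G^{\sigma_0}$. Then $\sigma(t)\le\sigma_*$ for all $t$, and
\begin{align}\label{limit}
\lim_{t\to\pm\infty}\sigma(t)=\min\Big\{\sigma_*,\ \frac{\pi}{2\kappa_1}\Big\}.
\end{align}
Moreover:
\begin{description}
\item[(a)] if $\sigma_0<\frac\pi{2\kappa_1}$, then $\limsup_{|t|\to\infty}\|u(t)\|_{G^{\sigma_0}}<\infty$;
\item[(b)] if $\sigma_0=\frac\pi{2\kappa_1}$, then $\|u(t)\|_{G^{\sigma_0}}\to\infty$ as $|t|\to\infty$, the value $+\infty$ being allowed;
\item[(c)] if $\sigma_0>\frac\pi{2\kappa_1}$, then $u(t)\notin G^{\sigma_0}$ for all large $|t|$.
\end{description}
\end{theorem}

For example, let $u_0=Ae^{-x^2}$, so that $\sigma_*=\infty$. If $A<0$, there is no negative eigenvalue and $\sigma(t)\to\infty$. If $A>0$, there is one, and $\sigma(t)$ has a finite limit. By scaling, no space $G^{\sigma_0}$ is invariant under the flow. So the second question has a positive answer for small data and a negative answer in general. For explicit two-soliton solutions, the motion of complex poles was studied earlier by Bona and Weissler \cite{BW}.

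The number $\pi/(2\kappa_1)$ is the distance from the real axis to the poles of the tallest soliton. To reach it we need the following form of soliton resolution. Here $H^\infty$ denotes the real-valued functions that lie in every $H^n(\R)$.

\begin{theorem}\label{thm3}
Let $u_0\in H^\infty$. For each eigenvalue $-\kappa_j^2$ there is a function $x_j(t)$, with $x_j(t)/t\to4\kappa_j^2$ as $|t|\to\infty$, such that the following limits hold in $C^\infty_{\rm loc}(\R)$:
\begin{description}
\item[(a)] $u(t,x_j(t)+\cdot)\to12\kappa_j^2\sech^2(\kappa_j\,\cdot)$ as $|t|\to\infty$;
\item[(b)] $u(t_n,y_n+\cdot)\to0$ whenever $|t_n|\to\infty$ and $|y_n-x_j(t_n)|\to\infty$ for every $j$.
\end{description}
\end{theorem}

For data with enough decay, the emergence of solitons is classical; see Eckhaus and Schuur \cite{ES}. Functions in $G^{\sigma_0}$ need not be integrable, so those results do not apply here.

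The proofs go as follows.
\begin{description}
\item[(1)] We compare $E_n(q)$ with $\|\partial_x^nq\|_{L^2}^2$ for all $n$ at once. The resulting estimate replaces the almost conservation laws of \cite{SdS,HW} by exact ones and gives Theorem \ref{thm1}. It also shows that the nonlinear terms matter less as $n$ grows.
\item[(2)] We show that every limit of translates of $q(t)$, as $|t|\to\infty$, is reflectionless and has at most one eigenvalue. This gives Theorem \ref{thm3}. Together with (1), it gives the lower bound in \eqref{limit}.
\item[(3)] We remove the tallest soliton by a Darboux transformation. The new solution is analytic in a wider strip, and this lets us locate a pole of $u(t)$.
\end{description}
Several ideas here are borrowed. The use of a hyperbolic cosine weight and its Taylor series follows \cite{HW}. Exact conserved energies equivalent to Sobolev norms were built from generating functions by Koch and Tataru \cite{KT} and by Killip, Vi\c{s}an and Zhang \cite{KVZ}. That limit points are reflectionless was proved for spatial translations by Remling \cite{R}, building on Breimesser and Pearson \cite{BP}. Kotani \cite{Ko} extended this to the KdV flow on a special class of data. The argument of the Green function, which we use to detect this property, is the $\xi$ function of Gesztesy and Simon \cite{GS}, up to a factor $\pi$.

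We do not claim that the dependence of $\sigma_1$ on the size of the datum is optimal, and we obtain no rate of convergence in \eqref{limit}. For recent work on other equations, see \cite{BC,FP} for generalized and modified KdV equations, \cite{AK} for periodic equations with general dispersion, and \cite{W} for the periodic Benjamin-Ono equation. The last paper proves a fixed radius for small data and mentions the conjecture that integrability prevents the decay of the radius for KdV.

\section{Preliminaries}

\subsection{Norms and well posedness}

The function $q=-u/6$ solves
\begin{align}\label{kdvq}
q_t+q_{xxx}=6qq_x .
\end{align}
We call a real solution $q\in C^\infty(\R^2)$ \emph{admissible} if $\sup_t\|q(t)\|_{H^n}<\infty$ for every $n$. By \cite{BS}, each $q_0\in H^\infty$ generates a unique admissible solution. This applies in particular to real $q_0\in G^{\sigma_0}$. The equation is invariant under $q(t,x)\mapsto q(-t,-x)$.

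We write $\|\cdot\|$ for the $L^2(\R)$ norm, and put
$$
c_n(\sigma)=\frac{(2\sigma)^{2n}}{(2n)!},\qquad \|f\|_{\sigma,N}^2=\sum_{n=0}^Nc_n(\sigma)\|\partial_x^nf\|^2,\qquad \|f\|_\sigma=\lim_{N\to\infty}\|f\|_{\sigma,N}.
$$
Since $\|f\|_\sigma^2=\int\cosh(2\sigma\xi)|\widehat f|^2\dd\xi$, we have
\begin{align}\label{equiv}
\tfrac12\|f\|_{G^\sigma}^2\le\|f\|_\sigma^2\le\|f\|_{G^\sigma}^2 .
\end{align}
The soliton profile $Q_\kappa(x)=-2\kappa^2\sech^2(\kappa x)$ has Fourier transform a multiple of $\xi/\sinh(\frac{\pi\xi}{2\kappa})$. Hence $Q_\kappa\in G^\sigma$ if and only if $\sigma<\frac\pi{2\kappa}$.

\subsection{Multi-linear forms for the conserved energies}

For $q\in H^\infty$, let $w=\sum_{j\ge0}a_j\eps^{j+1}$ be the unique formal power series solving the Riccati equation
\begin{align}\label{ric}
w=\eps(q+w_x-w^2).
\end{align}
Thus $a_0=q$ and $a_{j+1}=\partial_xa_j-\sum_{i+l=j-1}a_ia_l$. Each $a_j$ is a polynomial in $q,\dots,\partial_x^jq$ without constant term. Writing $[\eps^d]$ for the coefficient of $\eps^d$, we define
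\begin{align}\label{En}
E_n(q)=(-1)^n\int_\R[\eps^{2n+2}]\,w^2\dd x=(-1)^{n+1}\lim_{\ell\to\infty}\int_{-\ell}^\ell a_{2n+2}\dd x .
\end{align}
By Miura, Gardner and Kruskal \cite{MGK}, along solutions of \eqref{kdvq} each $\partial_ta_j$ is the $x$-derivative of a differential polynomial in $q$. Therefore $E_n(q(t))$ is constant for every admissible solution.

Let $\mathcal T_r$, $r\ge0$, be the set of planar rooted trees with $r+2$ leaves in which every other vertex has exactly two children. Such a tree has $2r+2$ edges. The cardinality of $\mathcal T_r$ is a Catalan number, and it is at most $4^r$. Attach frequencies $\xi_1,\dots,\xi_{r+2}$ to the leaves from left to right. For an edge $e$, let $\xi_e$ be the sum of the frequencies of the leaves descending from $e$. For $r\le n$, define
\begin{align}\label{Mnr}
M_{n,r}(\xi_1,\dots,\xi_{r+2})=(-1)^{n+r}\sum_{T\in\mathcal T_r}[\eps^{2n-2r}]\prod_{e\in T}\frac1{1-i\eps\xi_e}.
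\end{align}

\begin{lemma}\label{lem-tree}
We have $E_n(q)=\|\partial_x^nq\|^2+F_n(q)$, where
$$
F_n(q)=\sum_{r=1}^n(2\pi)^{-\frac r2}\int_{\xi_1+\cdots+\xi_{r+2}=0}M_{n,r}\prod_{i=1}^{r+2}\widehat q(\xi_i).
$$
\end{lemma}

\begin{proof}
Equation \eqref{ric} reads $w=\mathcal K(q-w^2)$, where $\mathcal K=\sum_{j\ge0}\eps^{j+1}\partial_x^j$ has symbol $\eps/(1-i\eps\xi)$. Iterating, we find that the part of $w^2$ of degree $r+2$ in $q$ is a sum over $T\in\mathcal T_r$. Each leaf carries $q$, each edge carries $\mathcal K$, and each vertex with children multiplies its two inputs. The $r$ such vertices other than the root each contribute a minus sign. The edges contribute the power $\eps^{2r+2}$, so \eqref{En} gives the multiplier \eqref{Mnr}. For $r=0$ it equals $(-1)^n[\eps^{2n}](1+\eps^2\xi_1^2)^{-1}=\xi_1^{2n}$ on $\xi_1+\xi_2=0$.
\end{proof}

\subsection{Weyl solutions}\label{sub-weyl}

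Let $q$ be admissible and $\HH(t)=-\partial_x^2+q(t)$. We use basic Weyl theory as in \cite[Chapter 9]{Tes}. Equation \eqref{kdvq} is the compatibility condition of the Lax system
\begin{align}\label{lax}
\psi_{xx}=(q-\lambda)\psi,\qquad \psi_t=(2q+4\lambda)\psi_x-q_x\psi .
\end{align}
Let $\Phi(t,x,\lambda)$ be the matrix that sends $(\psi,\psi_x)(0,0)$ to $(\psi,\psi_x)(t,x)$. It is entire in $\lambda$, real for real $\lambda$, and has determinant one. By Gronwall's inequality, for $\lambda$ in a bounded set,
\begin{align}\label{gron}
|\Phi(t,x,\lambda)^{\pm1}|\le e^{C(|t|+|x|)},\qquad \big|\big(\Phi(t,x,\lambda)\Phi(0,x,\lambda)^{-1}\big)^{\pm1}\big|\le e^{C|t|}.
\end{align}
The second bound shows that square integrability of $\psi$ near $+\infty$, or near $-\infty$, is preserved in time. Since $q(t,x)\to0$ as $|x|\to\infty$, the spectrum of $\HH(t)$ consists of $[0,\infty)$ and the simple eigenvalues $\lambda_j=-\kappa_j^2$, which do not depend on $t$. We choose real eigenfunctions $\phi_j(t,x)$ solving \eqref{lax}. Integration by parts gives $\frac{\rm d}{{\rm d}t}\|\phi_j\|^2=-4\int q_x\phi_j^2\dd x=0$, so we may assume $\|\phi_j(t)\|=1$.

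For $\lambda\notin[0,\infty)$ let $k=\sqrt\lambda$ with $\im k>0$. For nonreal $\lambda$, let $\psi_\pm(t,x,\lambda)$ be the solution of \eqref{lax} that is square integrable near $x=\pm\infty$ and equals $1$ at $(0,0)$. It has no zeros. Put
$$
m_\pm=\pm\frac{\partial_x\psi_\pm}{\psi_\pm},\qquad m_\pm^0(\lambda)=m_\pm(0,0,\lambda),\qquad g=\frac{-1}{m_++m_-}=\frac{-\psi_+\psi_-}{m_+^0+m_-^0}.
$$
Then $\psi_\pm=\Phi_{11}\pm m_\pm^0\Phi_{12}$, and $g(t,x,\lambda)$ is the diagonal Green function of $\HH(t)$. As functions of $\lambda$, $m_\pm$ and $g$ map the upper half-plane $\C_+$ into itself and are meromorphic off $[0,\infty)$. We also have
\begin{align}\label{imm}
\int_x^\infty\Big|\frac{\psi_+(t,y,\lambda)}{\psi_+(t,x,\lambda)}\Big|^2\dd y=\frac{\im m_+(t,x,\lambda)}{\im\lambda}.
\end{align}

We need one deeper fact. It is a consequence of the quasi-Szeg\H{o} condition of Killip and Simon \cite[Theorem 1.2]{KS}, which refines a theorem of Deift and Killip \cite{DK}.

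\begin{proposition}[\cite{KS}]\label{prop-KS}
If $q_0\in L^2(\R)$ is real, then $\log\im m_\pm^0(\lambda+i0)\in L^1_{\rm loc}(0,\infty)$. In particular, $\im m_\pm^0(\lambda+i0)>0$ for almost every $\lambda>0$.
\end{proposition}

\section{Point-wise bounds for $M_{n,r}$ and estimates for $E_n$}

\subsection{Bounds for the multipliers}

Throughout this subsection $r\ge1$, $\xi_1+\cdots+\xi_{r+2}=0$, and $\Xi=\frac12\sum_i|\xi_i|$. The positive frequencies add up to $\Xi$, and the negative ones add up to $-\Xi$.

\begin{lemma}\label{lem-M1}
Let $n\ge r$ and $d=2n-2r$. Then $|M_{n,r}|\le8^r\binom{d+r}{r}\Xi^d$.
\end{lemma}

\begin{proof}
Fix $T\in\mathcal T_r$. We say that a power series in $\eps$ is majorized by another if its coefficients are bounded in modulus by those of the other. The two edges at the root carry opposite frequencies $\pm\eta$. The product of their factors in \eqref{Mnr} is $(1+\eps^2\eta^2)^{-1}$, which is majorized by $(1-\eps|\eta|)^{-1}$. So we may discard one of these two edges. Since $r\ge1$, we can discard one that does not end in a leaf.

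There remain $2r+1$ edges, and all satisfy $|\xi_e|\le\Xi$. Among them are the $r+2$ edges that end in leaves. At most one positive and one negative $\xi_i$ have modulus greater than $\Xi/2$, so at least $r$ edges satisfy $|\xi_e|\le\Xi/2$. Hence the product in \eqref{Mnr} is majorized by
$$
(1-\eps\Xi)^{-r-1}\,(1-\eps\Xi/2)^{-r}.
$$
The coefficients of $(1-\eps)^{-r-1}$ are $\binom{j+r}{r}$, which increase with $j$. Those of $(1-\eps/2)^{-r}$ add up to $2^r$. So the coefficient of $\eps^d$ is at most $2^r\binom{d+r}r\Xi^d$. It remains to sum over at most $4^r$ trees.
\end{proof}

Let $s_N(y)=\sum_{j=0}^{2N}y^j/j!$. For $y,y'\ge0$ we have
\begin{align}\label{sN}
s_N(y+y')\le s_N(y)s_N(y'),\qquad s_N(y)\le3\sum_{n=0}^N\frac{y^{2n}}{(2n)!}.
\end{align}
The first inequality follows from the binomial theorem. The second holds because each odd term of $s_N$ is at most the sum of its two neighbors.

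\begin{lemma}\label{lem-M2}
For $\sigma>0$ and integers $1\le\nu\le N$,
$$
\sum_{n=\max\{\nu,r\}}^Nc_n(\sigma)|M_{n,r}|\le\frac{(32\sigma^2)^r}{r!}\prod_{i=1}^{r+2}s_N(2\sigma|\xi_i|)^{\frac12}\prod_{i=3}^{r+2}\frac1{\max\{\nu,2\sigma|\xi_i|\}}.
$$
\end{lemma}

\begin{proof}
Put $X=2\sigma\Xi$ and $d=2n-2r$. We may assume $X>0$. Lemma \ref{lem-M1} gives
$$
c_n(\sigma)|M_{n,r}|\le\frac{(32\sigma^2)^r}{r!}A_n,\qquad A_n=\frac{(d+r)!}{(d+2r)!}\,\frac{X^d}{d!}.
$$
Since $d+r\ge n\ge\nu$ and $((d+r)!)^2\le d!\,(d+2r)!$, we have both
$$
A_n\le\nu^{-r}\frac{X^d}{d!}\qquad\text{and}\qquad A_n\le X^{-r}\frac{X^{d+r}}{(d+r)!}.
$$
Summing in $n$ gives $\sum_nA_n\le\max\{\nu,X\}^{-r}s_N(X)$. Now $X\ge2\sigma|\xi_i|$ for every $i$. Applying \eqref{sN} once to the positive and once to the negative frequencies gives $s_N(X)^2\le\prod_is_N(2\sigma|\xi_i|)$. The lemma follows.
\end{proof}

\subsection{Estimates for $E_n$}

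\begin{proposition}\label{prop-key}
Let $f\in H^\infty$, $\sigma>0$ and $1\le\nu\le N$. Then
\begin{align}\label{key}
\sum_{n=\nu}^Nc_n(\sigma)|F_n(f)|\le3\|f\|_{\sigma,N}^2\Big(\exp\big(32\,\sigma^{\frac32}\nu^{-\frac12}\|f\|_{\sigma,N}\big)-1\Big).
\end{align}
In particular, $\EE_\sigma(f)<\infty$ whenever $f\in G^\sigma$.
\end{proposition}

\begin{proof}
Let $h(\xi)=s_N(2\sigma|\xi|)^{1/2}|\widehat f(\xi)|$ and $\omega(\xi)=\max\{\nu,2\sigma|\xi|\}^{-1}$. Then $\|h\|^2\le3\|f\|_{\sigma,N}^2$ by \eqref{sN}, and $\|\omega\|^2=2/(\sigma\nu)$. By Lemmas \ref{lem-tree} and \ref{lem-M2} and the Cauchy-Schwarz inequality, the left side of \eqref{key} is at most
$$
\sum_{r\ge1}\frac{(32\sigma^2)^r}{r!}(2\pi)^{-\frac r2}\|h\|^2\|h\omega\|_{L^1}^r
\le3\|f\|_{\sigma,N}^2\sum_{r\ge1}\frac1{r!}\Big(32\sqrt{\tfrac3\pi}\,\sigma^{\frac32}\nu^{-\frac12}\|f\|_{\sigma,N}\Big)^r.
$$
This proves \eqref{key}. For the last statement, take $\nu=1$ and let $N\to\infty$.
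\end{proof}

Because of the factor $\nu^{-1/2}$, the following converse applies to functions of any size.

\begin{corollary}\label{cor-key}
Let $f\in H^\infty$, $\sigma>0$, $K>0$ and $\nu\ge1$. Suppose that
\begin{align}\label{hyp}
\|f\|_{\sigma,\nu-1}^2+\sum_{n=\nu}^\infty c_n(\sigma)|E_n(f)|\le K^2,\qquad 300\,\sigma^{\frac32}K\le\nu^{\frac12}.
\end{align}
Then $f\in G^\sigma$ and $\|f\|_\sigma^2\le2K^2$.
\end{corollary}

\begin{proof}
Fix $N\ge\nu$. The function $y(s)=\|f\|_{s,N}$ is continuous on $[0,\sigma]$, and $y(0)\le K$. The hypothesis \eqref{hyp} also holds with any $s\le\sigma$ in place of $\sigma$. So \eqref{key} gives
$$
y(s)^2\le K^2+3y(s)^2\Big(\exp\frac{32\,y(s)}{300\,K}-1\Big).
$$
Since $3(e^{32\sqrt2/300}-1)<\frac12$, the value $y(s)=\sqrt2K$ is impossible. Hence $y(\sigma)<\sqrt2K$, and we let $N\to\infty$.
\end{proof}

\section{Long-time behavior of smooth solutions}

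In this section we prove Theorem \ref{thm3}. Let $q$ be admissible. The functions $\phi_j(0,\cdot)$ have countably many zeros in all. After a translation, we may therefore assume $\phi_j(0,0)\ne0$ for every $j$.

We consider sequences $(t_n,y_n)$ with $L_n=|t_n|+|y_n|\to\infty$. After passing to a subsequence,
\begin{align}\label{dir}
\frac{(t_n,y_n)}{L_n}\to(\tau,\eta),\quad |\tau|+|\eta|=1,\qquad\text{and we put}\quad\theta(\lambda)=\eta k+4\tau k^3 .
\end{align}

\subsection{Growth of the Weyl solutions}

\begin{lemma}\label{lem-growth}
Let $\lambda$ be nonreal. For all $t,x$,
\begin{align}\label{mbound}
|m_\pm(t,x,\lambda)|\le2|k|+\frac{2\|q_0\|^2}{|\im\lambda|}.
\end{align}
If \eqref{dir} holds, then
\begin{align}\label{growth}
L_n^{-1}\log|\psi_\pm(t_n,y_n,\lambda)|\to\mp\im\theta(\lambda).
\end{align}
\end{lemma}

\begin{proof}
By the reflection symmetry it suffices to treat $\psi_+$. Let $b=m_+-ik$. Integrating the identity $\partial_x\big(e^{ikx}(\partial_x\psi_+-ik\psi_+)\big)=e^{ikx}q\psi_+$ gives
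$$
b(t,x)=-\int_x^\infty e^{ik(y-x)}q(t,y)\frac{\psi_+(t,y)}{\psi_+(t,x)}\dd y .
$$
By \eqref{imm} and the Cauchy-Schwarz inequality,
$$
|b(t,x)|^2\le\frac{|k|+|b(t,x)|}{|\im\lambda|}\int_x^\infty e^{-2(y-x)\im k}q(t,y)^2\dd y .
$$
Since $\|q(t)\|=\|q_0\|$, this implies \eqref{mbound}. Integrating the same inequality in $x$ then gives $\sup_t\|b(t)\|<\infty$.

Now let $\Theta=\log|\psi_+|+\im(kx+4k^3t)$. By \eqref{lax},
$$
\Theta(0,0)=0,\qquad\Theta_x=\re b,\qquad\Theta_t=\re(4\lambda b+2qm_+-q_x).
$$
So $\Theta_x$ and $\Theta_t$ are bounded in $L^2_x$, uniformly in $t$. Let $L=|t|+|x|$. Integrate along the broken line $(0,0)\to(0,y)\to(t,y)\to(t,x)$, and average over $y\in[0,L]$. The Cauchy-Schwarz inequality gives
$$
|\Theta(t,x)|\le C_\lambda\big(L^{\frac12}+|t|L^{-\frac12}+L^{\frac12}\big)\le3C_\lambda L^{\frac12},
$$
and \eqref{growth} follows.
\end{proof}

\subsection{The positive spectrum}

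\begin{lemma}\label{lem-rad}
If $|t_n|+|y_n|\to\infty$, then $\arg g(t_n,y_n,\lambda+i0)\to\frac\pi2$ weak-$*$ in $L^\infty(0,\infty)$.
\end{lemma}

\begin{proof}
We may assume \eqref{dir}. In this proof $\theta$ is continued analytically from $\C_+$ across $(0,\infty)$, where it is real. Its derivative $(\eta+12\tau\lambda)/(2k)$ has at most one positive zero. The arguments lie in $[0,\pi]$, so it suffices to prove the convergence near each $\lambda_0>0$ with $\theta'(\lambda_0)\ne0$. The reflection symmetry preserves $g$ and changes the sign of $\theta$, so we may assume $\theta'(\lambda_0)>0$. Put
$$
\rho_n(\lambda)=\frac{\psi_+(t_n,y_n,\lambda)}{\psi_-(t_n,y_n,\lambda)},\qquad\lambda\in\C_+ .
$$
We divide the proof into four steps.

\textbf{Step 1. Boundary values.} By Proposition \ref{prop-KS}, for almost every $\lambda>0$ the limits $m_\pm^0(\lambda+i0)$ exist and lie in $\C_+$. For such $\lambda$, the functions $\psi_\pm=\Phi_{11}\pm m^0_\pm\Phi_{12}$ do not vanish. Comparing values and derivatives at $(0,0)$, we find
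$$
\psi_-=\alpha\overline{\psi_+}+\beta\psi_+,\qquad\alpha=\frac{m_+^0+m_-^0}{2i\im m_+^0},\qquad\beta=-\frac{\overline{m_+^0}+m_-^0}{2i\im m_+^0}.
$$
Note that $|\alpha|^2-|\beta|^2=\im m_-^0/\im m_+^0>0$. Let $R=\beta/\alpha$, so that $|R|<1$. Let $z_n$ be the value of $\psi_+/\overline{\psi_+}$ at $(t_n,y_n)$, so that $|z_n|=1$. Then
\begin{align}\label{bdry}
\rho_n=\frac{z_n}{\alpha+\beta z_n},\qquad g(t_n,y_n,\lambda+i0)=\frac{i|\psi_+|^2}{2\im m_+^0}(1+Rz_n).
\end{align}
Since $(|\alpha|^2-|\beta|^2)/(2|\alpha|)\le|\alpha+\beta z_n|\le2|\alpha|$, we obtain
\begin{align}\label{hbound}
\big|\log|\rho_n|\big|\le h:=\log\frac{|m_+^0+m_-^0|}{\min\{\im m_+^0,\im m_-^0\}}.
\end{align}
The function $h$ does not depend on $n$. The logarithm of the modulus of a holomorphic map $\C_+\to\C_+$ has locally integrable boundary values. Together with Proposition \ref{prop-KS}, this gives $h\in L^1_{\rm loc}(0,\infty)$.

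\textbf{Step 2. An upper bound near $\lambda_0$.} Let $D$ be the disc with center $\lambda_0$ and radius $\lambda_0/2$. Let $D_+=D\cap\C_+$ and $I=D\cap\R$. The function $U_n=\log|\rho_n|$ is harmonic in $\C_+$. At $(t_n,y_n)$, we have $\psi_\pm\cdot(1,\pm m_\pm)^{\mathsf T}=\Phi\,(1,\pm m_\pm^0)^{\mathsf T}$. For $m\in\C_+$, the length of $(1,m)$ is comparable to $|m+i|$. So by \eqref{gron}, on bounded subsets of $\C_+$,
\begin{align}\label{Un}
|U_n|\le CL_n+\sum_\pm\Big(\log|m_\pm^0+i|+\log|m_\pm(t_n,y_n,\cdot)+i|\Big).
\end{align}

If $m:\C_+\to\C_+$ is holomorphic, then $(\log|m+i|)^2\le C\re\sqrt{1-im}$, and the right side is a positive harmonic function. Hence, for fixed $n$, the functions $U_n(\cdot+is)$, $0<s<1$, are bounded in $L^2(I)$. They therefore converge in $L^1(I)$, as $s\to0$, to the boundary values found in Step 1.

Let $P$ denote the Poisson integral in $\C_+$, and set $V_n=U_n-P[1_IU_n]$. Then $V_n(\cdot+is)\to0$ in $L^1(I)$. By the reflection principle, $V_n$ extends to a harmonic function on $D$ that is odd in $\im\lambda$. By \eqref{hbound}, \eqref{Un} and \eqref{mbound},
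$$
|V_n|\le CL_n+C\big|\log\im\lambda\big|+P[1_Ih]\qquad\text{on }D_+ .
$$
By \eqref{growth} and dominated convergence, $V_n/L_n\to-2\im\theta$ in $L^1(D)$. These functions are harmonic, so their gradients converge locally uniformly in $D$. Recall that $\theta'(\lambda_0)>0$ and that $V_n=0$ on $I$. So there are $c>0$ and a smaller disc $D'$, centered at $\lambda_0$, such that $V_n\le-cL_n\im\lambda$ on $D'_+=D'\cap\C_+$ for large $n$. Hence
\begin{align}\label{rhobound}
\log|\rho_n|\le P[1_Ih]-cL_n\im\lambda\qquad\text{on }D_+'.
\end{align}

\textbf{Step 3. The powers of $\rho_n$ tend weakly to zero.} Let $O$ be the outer function on $\C_+$ with $\log|O|=P[1_Ih]$. By \eqref{rhobound}, $f_n=\rho_n/O$ satisfies $|f_n|\le e^{-cL_n\im\lambda}$ on $D_+'$. Let $I'=D'\cap\R$. For $\chi\in C_c^\infty(D')$ and $l\ge1$, Stokes' formula gives
$$
\Big|\int_{I'}\chi f_n^l\dd\lambda\Big|=2\Big|\int_{D'_+}f_n^l\,\bar\partial\chi\dd A\Big|\to0 .
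$$
Since $|f_n|\le1$, it follows that $f_n^l\to0$ weak-$*$ in $L^\infty(I')$. For $\delta>0$, let
$$
I_\delta=\{\lambda\in I': h\le\delta^{-1},\ |R|\le1-\delta\}.
$$
On $I_\delta$ both $|O|=e^h$ and $|\beta|\le e^h$ are bounded. Hence $(\beta\rho_n)^l\to0$ weak-$*$ in $L^\infty(I_\delta)$ for each $l\ge1$.

\textbf{Step 4. Conclusion.} Define
$$
\zeta_n=1-\frac{1-|R|^2}{1+Rz_n}=R\,\frac{z_n+\overline R}{1+Rz_n}=|R|^2+(1-|R|^2)\beta\rho_n .
$$
The second expression shows that $|\zeta_n|=|R|$. The third, with Step 3, shows that $\zeta_n^l\to|R|^{2l}$ weak-$*$ in $L^\infty(I_\delta)$. By \eqref{bdry},
$$
\arg g(t_n,y_n,\lambda+i0)-\frac\pi2=\arg(1+Rz_n)=-\arg(1-\zeta_n)=\im\sum_{l\ge1}\frac{\zeta_n^l}l .
$$
On $I_\delta$ the series converges uniformly in $n$ and $\lambda$, and each term has a real weak limit. So the left side tends to zero weak-$*$ on $I_\delta$. The left side is bounded, and $|I'\setminus I_\delta|\to0$ as $\delta\to0$. This proves the lemma.
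\end{proof}

\subsection{The negative spectrum}

Let $x_j(t)$ be a point at which $|\phi_j(t,\cdot)|$ is maximal. Since $\kappa_j^2\le-\int q\phi_j^2\dd x\le\|q_0\|\,\|\phi_j\|_{L^\infty}$, we have
\begin{align}\label{peak}
|\phi_j(t,x_j(t))|\ge\kappa_j^2/\|q_0\|.
\end{align}

\begin{lemma}\label{lem-speed}
We have $x_j(t)/t\to4\kappa_j^2$ as $|t|\to\infty$.
\end{lemma}

\begin{proof}
Let $|t_n|\to\infty$ and $y_n=x_j(t_n)$, and assume \eqref{dir}. Since $\phi_j(0,0)\ne0$, both $m_\pm^0$ are holomorphic near $\lambda_j$, and $\psi_\pm(t,x,\lambda_j)=\phi_j(t,x)/\phi_j(0,0)$. The functions $L_n^{-1}\log|\psi_\pm(t_n,y_n,\cdot)|$ are subharmonic near $\lambda_j$. By \eqref{gron}, they are bounded above there uniformly in $n$. Apply the sub-mean value inequality on a small circle about $\lambda_j$. Then \eqref{peak}, \eqref{growth} and Fatou's lemma give
$$
0\le\limsup_{n\to\infty}L_n^{-1}\log|\psi_\pm(t_n,y_n,\lambda_j)|\le\mp\im\theta(\lambda_j)=\mp(\eta\kappa_j-4\tau\kappa_j^3).
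$$
This holds for both signs, so $\eta=4\kappa_j^2\tau$. In particular $\tau\ne0$, and $y_n/t_n\to4\kappa_j^2$. Every sequence has a subsequence satisfying \eqref{dir}, so the lemma follows.
\end{proof}

\subsection{The proof of Theorem \ref{thm3}}

Let $|t_n|\to\infty$, $y_n\in\R$, and $q_n=q(t_n,y_n+\cdot)$. A subsequence converges in $C^\infty_{\rm loc}$ to some $p\in H^\infty$. It suffices to identify every such limit. Let $\HH_n=-\partial_x^2+q_n$ and $\HH_p=-\partial_x^2+p$, and let $g_p(x,\lambda)$ be the diagonal Green function of $\HH_p$.

\textbf{Step 1. The limit is reflectionless.} The $q_n$ are uniformly bounded and converge locally uniformly. So the resolvent identity gives $g(t_n,y_n+x,\lambda)\to g_p(x,\lambda)$ for $x\in\R$ and $\lambda\in\C_+$. The arguments of these functions are uniformly bounded and harmonic in $\lambda$, so their boundary values converge weak-$*$. By Lemma \ref{lem-rad}, for each $x$,
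\begin{align}\label{refl}
\arg g_p(x,\lambda+i0)=\tfrac\pi2\qquad\text{for a.e. }\lambda>0 .
\end{align}

\textbf{Step 2. The limit has at most one negative eigenvalue.} Suppose $\HH_p\phi=\mu\phi$, with $\mu<0$, $\phi$ real and $\|\phi\|=1$. Then $\|(\HH_n-\mu)\phi\|=\|(q_n-p)\phi\|\to0$. All the $\HH_n$ have the same spectrum, and its negative points are isolated simple eigenvalues. By the spectral theorem, $\mu=\lambda_j$ for some $j$, and
$$
\pm\phi_j(t_n,y_n+\cdot)\to\phi\quad\text{in }L^2
$$
for suitable signs. These functions are bounded in $H^1$, so the convergence is also uniform. Since $\phi$ vanishes at infinity, \eqref{peak} shows that $x_j(t_n)-y_n$ is bounded. By Lemma \ref{lem-speed}, this can happen for at most one $j$.

\textbf{Step 3. The limit is zero or a soliton.} Suppose that $\HH_p$ has the eigenvalue $-\kappa^2<0$, with normalized eigenfunction $\phi$. Fix $x$. On $(-\infty,0)$, the function $g_p(x,\cdot)$ is real, increasing away from its poles, and positive near $-\infty$. Its only possible pole is $-\kappa^2$. So on the negative axis its argument equals $\pi1_{(-\kappa^2,\gamma)}$, for some $\gamma=\gamma(x)\in[-\kappa^2,0]$. Together with \eqref{refl}, this determines $g_p$ up to a positive factor. The factor is fixed by $g_p\sim i/(2k)$ as $\lambda\to-\infty$. Thus
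\begin{align}\label{gp}
g_p(x,\lambda)=\frac i{2k}\,\frac{\lambda-\gamma(x)}{\lambda+\kappa^2}=\frac i{2k}\Big(1-\frac{2\kappa\phi(x)^2}{\lambda+\kappa^2}\Big).
\end{align}
The last equality holds because the residue of $g_p$ at $-\kappa^2$ is $-\phi(x)^2$.

A product $f$ of two solutions of $\psi''=(p-\lambda)\psi$ satisfies $f'''=4(p-\lambda)f'+2p'f$. We apply this to $g_p$, and to $\phi^2$ at $\lambda=-\kappa^2$. Then \eqref{gp} gives $p'=-4\kappa(\phi^2)'$, so $p=-4\kappa\phi^2$. Consequently $\phi''=\kappa^2\phi-4\kappa\phi^3$. The nonzero $H^1$ solutions of this equation are $\pm\sqrt{\kappa/2}\,\sech(\kappa(x-a))$, $a\in\R$. Hence $p=Q_\kappa(\cdot-a)$.

If $\HH_p$ has no negative eigenvalue, the same argument gives $g_p=i/(2k)$. Then $p'=0$, and so $p=0$.

\textbf{Step 4. Conclusion.} In case (b), Step 2 shows that $\HH_p$ has no negative eigenvalue, so $p=0$. In case (a), take $y_n=x_j(t_n)$. A subsequence of $\phi_j(t_n,y_n+\cdot)$ converges in $C^2_{\rm loc}$ to an $L^2$ solution of $\HH_p\phi=\lambda_j\phi$. By \eqref{peak} it is not zero, and its modulus is maximal at the origin. Step 3 now gives $p=Q_{\kappa_j}$. Since $u=-6q$, the proof is complete. \qed

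\section{The analyticity radius for KdV}

\subsection{The proof of Theorem \ref{thm1}}

We may assume $u_0\ne0$. Let $\sigma=\sigma_1$. By \eqref{equiv} and the choice of $\sigma_1$, we have $\sigma^{3/2}\|q_0\|_\sigma\le\frac1{600}$. Conservation of the $E_n$ and Proposition \ref{prop-key} with $\nu=1$ give
$$
\EE_\sigma(q(t))=\EE_\sigma(q_0)\le\|q_0\|_\sigma^2\big(1+3(e^{32/600}-1)\big)\le2\|q_0\|_\sigma^2 .
$$
Thus $q(t)$ satisfies \eqref{hyp} with $\nu=1$ and $K=\sqrt2\|q_0\|_\sigma$. Corollary \ref{cor-key} yields $\|q(t)\|_\sigma\le2\|q_0\|_\sigma$. By \eqref{equiv}, $\|u(t)\|_{G^\sigma}\le2\sqrt2\|u_0\|_{G^\sigma}$. \qed

\subsection{Bounds for large time}

\begin{proposition}\label{prop-large}
Let $q$ be admissible. If $0<\sigma<\frac\pi{2\kappa_1}$ and $\EE_\sigma(q_0)<\infty$, then
$$
\limsup_{|t|\to\infty}\|q(t)\|_{\sigma}<\infty .
$$
\end{proposition}

\begin{proof}
\textbf{Step 1. The contribution of the solitons.} By Theorem \ref{thm3}(a), $\sum_j\|Q_{\kappa_j}\|^2\le\|q_0\|^2$. Hence $\sum_j\kappa_j^3<\infty$. Moreover,
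$$
\|Q_{\kappa_j}\|_\sigma^2=\kappa_j^3\|Q_1\|_{\kappa_j\sigma}^2\le\kappa_j^3\|Q_1\|_{\kappa_1\sigma}^2,
$$
and the last norm is finite because $\kappa_1\sigma<\pi/2$. By Proposition \ref{prop-key},
$$
B:=\sum_j\sum_{n\ge1}c_n(\sigma)|F_n(Q_{\kappa_j})|<\infty .
$$

\textbf{Step 2. The limit of each Sobolev norm.} We claim that, for fixed $n\ge1$,
\begin{align}\label{Fnlim}
\lim_{|t|\to\infty}F_n(q(t))=\sum_jF_n(Q_{\kappa_j}).
\end{align}
Let $\delta>0$. There are $J$, $\ell$ and $T$ such that, for $|t|\ge T$,
$$
\max_{0\le l\le2n}|\partial_x^lq(t,x)|\le\delta\qquad\text{outside }\ \bigcup_{j\le J}\,[x_j(t)-\ell,x_j(t)+\ell].
$$
Indeed, otherwise we could let $J,\ell,T\to\infty$ and obtain a sequence contradicting Theorem \ref{thm3}(b). The bound remains true when $J$ and $\ell$ are increased.

Now $F_n(q)$ is the integral of a polynomial in $q,\dots,\partial_x^{2n}q$ whose monomials have degree at least three. Since $q(t)$ is bounded in $H^{2n+1}$, the region outside the intervals contributes at most $C_n\delta$. For large $|t|$ the intervals are disjoint. By Theorem \ref{thm3}(a), the integral over the $j$-th one converges to the corresponding integral for $Q_{\kappa_j}$ over $[-\ell,\ell]$. Letting $\ell\to\infty$, then $J\to\infty$, and then $\delta\to0$, we obtain \eqref{Fnlim}.

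\textbf{Step 3. Conclusion.} Put $K^2=\EE_\sigma(q_0)+B+1$, and then choose $\nu$ with $\nu^{1/2}\ge300\sigma^{3/2}K$. Apply \eqref{Fnlim} to the finitely many $n<\nu$. For all large $|t|$, we obtain
$$
\|q(t)\|_{\sigma,\nu-1}^2=\sum_{n<\nu}c_n(\sigma)\big(E_n(q_0)-F_n(q(t))\big)\le\sum_{n<\nu}c_n(\sigma)|E_n(q_0)|+B+1 .
$$
So $q(t)$ satisfies \eqref{hyp}, and Corollary \ref{cor-key} gives $\|q(t)\|_\sigma^2\le2K^2$.
\end{proof}

\subsection{Removing the tallest soliton}

Suppose that $\kappa_1$ exists. The ground state $\phi_1$ has no zeros. Put
\begin{align}\label{darboux}
v=\frac{\partial_x\phi_1}{\phi_1},\qquad\text{so that}\quad q=v^2+v_x-\kappa_1^2,\qquad\text{and let}\quad\tilde q=v^2-v_x-\kappa_1^2 .
\end{align}
This is the classical Darboux transformation; see \cite{D,Mi}. We check the properties we need, since $q$ may not be integrable.

\begin{lemma}\label{lem-darboux}
Let $q$ be admissible with $\sigma_*>0$. Then $\tilde q$ is an admissible solution. The negative eigenvalues of $-\partial_x^2+\tilde q$ are $-\kappa_j^2$, $j\ge2$, and
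\begin{align}\label{Etilde}
E_n(\tilde q)=E_n(q)-(-1)^n\frac{2(2\kappa_1)^{2n+3}}{2n+3}.
\end{align}
In particular, $\EE_\sigma(\tilde q)$ is finite if and only if $\EE_\sigma(q)$ is finite.
\end{lemma}

\begin{proof}
By \eqref{lax}, $v$ is smooth and solves $v_t+v_{xxx}=6(v^2-\kappa_1^2)v_x$. So does $-v$. Miura's identity \cite{Mi} then shows that $\tilde q$ solves \eqref{kdvq}.

Fix $t$. The function $v$ is a global solution of $v_x=q+\kappa_1^2-v^2$, and $q\to0$ at infinity. By comparison, $v$ tends to $\kappa_1$ or $-\kappa_1$ at each end of the line. Since $\phi_1\in L^2$, we must have $v\to\mp\kappa_1$ as $x\to\pm\infty$. Hence $\phi_1(y)^2\le Ce^{-\kappa_1|y-x|}\phi_1(x)^2$ when $0\le x\le y$ or $y\le x\le0$. From $(\phi_1^2v_x)_x=\phi_1^2q_x$ we get
$$
v_x(x)=-\int_x^\infty\frac{\phi_1(y)^2}{\phi_1(x)^2}q_x(y)\dd y=\int_{-\infty}^x\frac{\phi_1(y)^2}{\phi_1(x)^2}q_x(y)\dd y .
$$
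So $v_x\in L^2$. The identity $v_{xx}=q_x-2vv_x$ gives $v_x\in H^\infty$ by induction. Therefore $\tilde q(t)=q(t)-2v_x(t)\in H^\infty$.

Let $A=\partial_x-v$. Then $-\partial_x^2+q+\kappa_1^2=A^*A$ and $-\partial_x^2+\tilde q+\kappa_1^2=AA^*$. These operators have the same nonzero eigenvalues. Also $\ker A^*=\{0\}$, because $1/\phi_1\notin L^2$. This proves the statement on eigenvalues.

In terms of $m=-\frac1{2\eps}-w$, equation \eqref{ric} reads $m_x+m^2=q+\frac1{4\eps^2}$. With $\Delta=\frac1{4\eps^2}-\kappa_1^2$, we have $(m-v)_x=\Delta-m^2+v^2$. It follows that
$$
\tilde m:=m+\frac{(m-v)_x}{m-v}=-v+\frac{\Delta}{m-v}\qquad\text{satisfies}\qquad\tilde m_x+\tilde m^2=\tilde q+\frac1{4\eps^2}.
$$
By uniqueness, the formal series associated with $\tilde q$ is $\tilde w=w-\partial_x\log\big(1+2\eps(v+w)\big)$. Integrating coefficient by coefficient gives
$$
\lim_{\ell\to\infty}\int_{-\ell}^\ell(\tilde w-w)\dd x=\log\frac{1+2\eps\kappa_1}{1-2\eps\kappa_1}.
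$$
The coefficient of $\eps^{2n+3}$ yields \eqref{Etilde}, by \eqref{En}.

Finally, \eqref{Etilde} shows that $\EE_\sigma(\tilde q(t))$ does not depend on $t$ and is finite for $\sigma<\sigma_*$. Corollary \ref{cor-key}, with $\nu=1$ and $\sigma$ small, bounds $\tilde q(t)$ in $G^\sigma$ uniformly in $t$. So $\tilde q$ is admissible.
\end{proof}

\subsection{The proof of Theorem \ref{thm2}}

\textbf{Step 1. The bound by $\sigma_*$ and the lower bound.} If $u(t)\in G^\sigma$, then $\EE_\sigma(q_0)=\EE_\sigma(q(t))<\infty$ by Proposition \ref{prop-key}. Hence $\sigma(t)\le\sigma_*$ for all $t$. In particular, $\EE_{\sigma_0}(q_0)<\infty$ and $\sigma_0\le\sigma_*$. Proposition \ref{prop-large} now gives statement (a), and also
$$
\liminf_{|t|\to\infty}\sigma(t)\ge\min\Big\{\sigma_*,\frac\pi{2\kappa_1}\Big\}.
$$
This proves \eqref{limit} when $\sigma_*\le\frac\pi{2\kappa_1}$.

\textbf{Step 2. A pole near the tallest soliton.} Suppose that $\sigma_*>\frac\pi{2\kappa_1}$, and fix $\sigma$ with
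$$
\frac\pi{2\kappa_1}<\sigma<\min\Big\{\sigma_*,\frac\pi{2\kappa_2}\Big\}.
$$
By Lemma \ref{lem-darboux} and Proposition \ref{prop-large}, $\tilde q(t)$ is bounded in $G^\sigma$ for large $|t|$. So the functions $p_t(z)=\tilde q(t,x_1(t)+z)$ form a normal family on $S_\sigma$. The solitons of $\tilde q$ have speeds $4\kappa_j^2\ne4\kappa_1^2$. Theorem \ref{thm3}(b), applied to $\tilde q$, therefore shows that $p_t\to0$ on $\R$ as $|t|\to\infty$. By Vitali's theorem, $p_t\to0$ locally uniformly in $S_\sigma$.

Let $f_t(x)=\phi_1(t,x_1(t))/\phi_1(t,x_1(t)+x)$. By \eqref{darboux} and the choice of $x_1(t)$,
$$
f_t''=(p_t+\kappa_1^2)f_t,\qquad f_t(0)=1,\qquad f_t'(0)=0 ,
$$
where the subscript $t$ is only a parameter. This linear equation extends $f_t$ holomorphically to $S_\sigma$, and $f_t(z)\to\cosh(\kappa_1z)$ locally uniformly there. By Hurwitz's theorem, for large $|t|$ the function $f_t$ has a zero $z_t$, with $z_t\to\frac{i\pi}{2\kappa_1}$. By \eqref{darboux} again,
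$$
q(t,x_1(t)+z)=p_t(z)-2\Big(\frac{f_t'}{f_t}\Big)'(z)
$$
for real $z$. The right side is meromorphic in $S_\sigma$ and has a double pole at $z_t$. Hence $\sigma(t)\le\im z_t$, and \eqref{limit} follows.

\textbf{Step 3. Statements (b) and (c).} Statement (c) follows from \eqref{limit}. For (b), suppose that $q(t_n)$ is bounded in $G^{\sigma_0}$ along a sequence with $|t_n|\to\infty$. The norm is invariant under translations. So Theorem \ref{thm3}(a) and weak compactness give $Q_{\kappa_1}\in G^{\sigma_0}$, which is false for $\sigma_0=\frac\pi{2\kappa_1}$. \qed

\begin{remark}
Suppose that $u_0$ belongs to $G^{\sigma_0}$ but to no $G^\sigma$ with $\sigma>\sigma_0$. Then $\sigma_*=\sigma_0$, so the limit \eqref{limit} equals $\min\{\sigma_0,\frac\pi{2\kappa_1}\}$. To see this, suppose that $\EE_{\sigma'}(q_0)<\infty$ for some $\sigma'>\sigma_0$. Put $K^2=\|q_0\|_{\sigma_0}^2+\EE_{\sigma'}(q_0)+1$, and choose $\nu$ with $\nu^{1/2}\ge300(\sigma')^{3/2}K$. By continuity of $\|q_0\|_{\sigma,\nu-1}$ in $\sigma$, condition \eqref{hyp} holds for some $\sigma\in(\sigma_0,\sigma')$. Corollary \ref{cor-key} then gives $u_0\in G^\sigma$, a contradiction.
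\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} J. Ahn, C. Kwak, Normal form smoothing and spatial analyticity for the dispersion-generalized periodic KdV equation, arXiv:2611.06313.

\bibitem{BC} M. Baldasso, S. Correia, Nonlinear smoothing implies improved lower bounds on the radius of spatial analyticity for nonlinear dispersive equations, arXiv:2507.13083.

\bibitem{BG} J. L. Bona, Z. Gruji\'c, Spatial analyticity properties of nonlinear waves, Math. Models Methods Appl. Sci. 13 (2003), 345--360.

\bibitem{BGK} J. L. Bona, Z. Gruji\'c, H. Kalisch, Algebraic lower bounds for the uniform radius of spatial analyticity for the generalized KdV equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005), 783--797.

\bibitem{BS} J. L. Bona, R. Smith, The initial-value problem for the Korteweg-de Vries equation, Philos. Trans. Roy. Soc. London Ser. A 278 (1975), 555--601.

\bibitem{BW} J. L. Bona, F. B. Weissler, Pole dynamics of interacting solitons and blowup of complex-valued solutions of KdV, Nonlinearity 22 (2009), 311--349.

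\bibitem{BP} S. V. Breimesser, D. B. Pearson, Asymptotic value distribution for solutions of the Schr\"odinger equation, Math. Phys. Anal. Geom. 3 (2000), 385--403.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Sharp global well-posedness for KdV and modified KdV on $\R$ and $\mathbb T$, J. Amer. Math. Soc. 16 (2003), 705--749.

\bibitem{D} P. Deift, Applications of a commutation formula, Duke Math. J. 45 (1978), 267--310.

\bibitem{DK} P. Deift, R. Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, Comm. Math. Phys. 203 (1999), 341--347.

\bibitem{ES} W. Eckhaus, P. Schuur, The emergence of solitons of the Korteweg-de Vries equation from arbitrary initial conditions, Math. Methods Appl. Sci. 5 (1983), 97--116.

\bibitem{FP} R. O. Figueira, M. Panthee, Evolution of the radius of analyticity for mKdV-type equations, arXiv:2603.25427.

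\bibitem{GS} F. Gesztesy, B. Simon, The xi function, Acta Math. 176 (1996), 49--71.

\bibitem{GK} Z. Gruji\'c, H. Kalisch, Local well-posedness of the generalized Korteweg-de Vries equation in spaces of analytic functions, Differential Integral Equations 15 (2002), 1325--1334.

\bibitem{HW} J. Huang, M. Wang, New lower bounds on the radius of spatial analyticity for the KdV equation, J. Differential Equations 266 (2019), 5278--5317; arXiv:1804.01628.

\bibitem{KP} T. Kappeler, J. P\"oschel, On the periodic KdV equation in weighted Sobolev spaces, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 841--853.

\bibitem{KM} T. Kato, K. Masuda, Nonlinear evolution equations and analyticity I, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986), 455--467.

\bibitem{KS} R. Killip, B. Simon, Sum rules and spectral measures of Schr\"odinger operators with $L^2$ potentials, Ann. of Math. 170 (2009), 739--782.

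\bibitem{KV} R. Killip, M. Vi\c{s}an, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019), 249--305.

\bibitem{KVZ} R. Killip, M. Vi\c{s}an, X. Zhang, Low regularity conservation laws for integrable PDE, Geom. Funct. Anal. 28 (2018), 1062--1090.

\bibitem{KT} H. Koch, D. Tataru, Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension, Duke Math. J. 167 (2018), 3207--3313.

\bibitem{Ko} S. Kotani, On limit set of KdV flow: An extension of Remling theorem, arXiv:1304.6785.

\bibitem{Mi} R. M. Miura, Korteweg-de Vries equation and generalizations. I. A remarkable explicit nonlinear transformation, J. Math. Phys. 9 (1968), 1202--1204.

\bibitem{MGK} R. M. Miura, C. S. Gardner, M. D. Kruskal, Korteweg-de Vries equation and generalizations. II. Existence of conservation laws and constants of motion, J. Math. Phys. 9 (1968), 1204--1209.

\bibitem{R} C. Remling, The absolutely continuous spectrum of one-dimensional Schr\"odinger operators, Math. Phys. Anal. Geom. 10 (2007), 359--373.

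\bibitem{SdS} S. Selberg, D. O. da Silva, Lower bounds on the radius of spatial analyticity for the KdV equation, Ann. Henri Poincar\'e 18 (2017), 1009--1023.

\bibitem{Tes} G. Teschl, Mathematical Methods in Quantum Mechanics, 2nd ed., Amer. Math. Soc., Providence, 2014.

\bibitem{Te} A. Tesfahun, Asymptotic lower bound for the radius of spatial analyticity to solutions of KdV equation, arXiv:1707.07810.

\bibitem{W} Y. Wang, Global well-posedness for the Benjamin-Ono equation with small periodic initial data in analytic spaces, arXiv:2605.27869.

\end{thebibliography}

\end{document}
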